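# Closed-loop Nash equilibria need not select the minimizer of the potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** For potential mean field games, the exact $N$-player Nash equilibria have been conjectured to converge to the minimizer of the potential. We show that this is false for closed-loop equilibria. In a smooth submodular game, for an open set of initial laws, the unique open-loop equilibria converge to the unique minimizer, while the unique closed-loop equilibria converge to a different mean field equilibrium. This follows from a jump condition for the Nash system, which we prove for the short-time Riemann problem in any dimension and for general Hamiltonians. It differs from the Rankine–Hugoniot condition because every player is pivotal inside a shock.

## 1. Introduction

Which mean field equilibria are limits of $N$-player Nash equilibria? For *approximate* Nash equilibria the answer is, roughly, all of them [La16, Fi, La20, Dj]. Bo, Wang and Yu [BWY] extend this theory to games of controls with reflected states. These results do not determine the limit of the *exact* equilibria. With nondegenerate noise, the $N$-player game typically has one equilibrium even when the mean field game has several. The master equation then has shocks, and the method of [CDLL] does not apply.

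For potential games there is a standard conjecture: exact equilibria select the minimizers of the associated mean field control problem. See the introductions of [CDe, CDi, DJS]. The best previous results all support it.

* **Open-loop equilibria.** It holds for linear-quadratic models [DFT, CDi]. Daudin, Jackson and Seeger [DJS, Theorem 1.8] prove it for smooth submodular potential games whenever the minimizer is unique and stable. They raise the extension to closed-loop equilibria in their Remark 1.1.
* **Closed-loop equilibria.** It holds in symmetric two-state models [CDFP, BZ].
* **Vanishing common noise.** The analogous statement holds for a suitable regularization of finite-state games [CDe].

This paper proves three things.

1. The conjecture is false for closed-loop equilibria, even under all the hypotheses of [DJS, Theorem 1.8]. The unique open-loop and closed-loop equilibria of the same game can have different limits (Corollary 3).
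2. No rule based only on the best-response map of the mean field game can predict the closed-loop limit. Adding to each player's cost a term that depends only on the *other* players can change that limit (Corollary 4).
3. For a terminal cost that switches between two phases, the phase selected in short time is given by an explicit jump condition. No potential or submodular structure is needed (Theorem 1).

Theorem 1 locates the shock to first order in the horizon; I do not prove a global-in-time description. Conjecture 1.4 of [DJS] is formulated for open-loop equilibria, and that version is not contradicted here.

## 2. Setting and results

Let $E=\mathbb R^d$ or $\mathbb T^d$, and give $\mathcal P(E)$ the weak topology. For $\mathbf x\in E^N$, let $m_{\mathbf x}$ be the empirical measure and $m_{\mathbf x}^{-i}$ the empirical measure of $(x_j)_{j\ne i}$. Player $i$ controls
$$dX^i_t=\alpha^i_t\,dt+\sqrt{2\nu}\,dW^i_t,$$
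where $\nu>0$ and the Brownian motions are independent. She minimizes
$$\mathbb E\Big[\int_0^T\big(L(X^i_t,\alpha_t^i)+f^i(\mathbf X_t)\big)dt+g^i(\mathbf X_T)\Big],\qquad f^i=f(x_i,m^{-i}_{\mathbf x}),\quad g^i=g(x_i,m^{-i}_{\mathbf x}).$$

Put $H(x,y)=\sup_a\{-a\cdot y-L(x,a)\}$. Equilibria are described by fields $Y^i(t,\mathbf x)$, through
$$\alpha^i=-H_y(x_i,Y^i),\qquad \mathcal L=\partial_t+\nu\sum_j\Delta_j+\sum_j\alpha^j\cdot D_j .$$
The closed-loop equilibrium is given by the Nash system
$$Y^i=D_iv^i,\qquad \mathcal Lv^i=H(x_i,Y^i)+\alpha^i\cdot Y^i-f^i,\qquad v^i(T)=g^i. \tag{CL}$$
The open-loop equilibrium is given by the Pontryagin system
$$\mathcal LY^i=H_x(x_i,Y^i)-D_if^i,\qquad Y^i(T)=D_ig^i. \tag{OL}$$
A *solution* is smooth with bounded derivatives of all orders, with bounds that may depend on $N$. Theorem 1 applies to any solution. For the counterexample we also verify existence and uniqueness.

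### The Riemann problem

Call a function of $(x,m)$, or of $m$ alone, *regular* if it has the form $F(x,\int\psi_1dm,\dots,\int\psi_ldm)$ with $F,\psi_1,\dots,\psi_l\in C_b^\infty$. Consider the terminal cost
$$g(x,m)=g_0(x,m)+\chi(m)\,h(x,m).$$
Here $\chi$ is a *switch of width* $\delta>0$ across a surface $\{\Phi=0\}$. This means that $\chi$ is regular, takes values in $[0,1]$, equals $0$ on $\{\Phi\le-\delta\}$, and equals $1$ on $\{\Phi\ge\delta\}$. We assume:

**(A1)** $H$ is smooth and $H_{yy}$ is bounded. The function $H$ and each of its derivatives are bounded on every set $E\times\{|y|\le R\}$.

**(A2)** $f,g_0,h,\Phi$ are regular. The functions $H_x(x,0)$, $D_xf$, $D_xg_0$, $D_xh$ vanish for $x$ outside a fixed compact set.

Let $n(x,m)=D_x\frac{\delta\Phi}{\delta m}(m,x)$ and $A(m)=\int|n|^2dm$. Define
$$B(m;a,b)=\int\Big[\nu\operatorname{div}_xn-H_y\big(x,\;D_xg_0+aD_xh+b\,h\,n\big)\cdot n\Big]dm .$$
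Near time $T$, $B(m;a,0)$ is the velocity of $\Phi$ when everyone expects the switch to take the value $a$. Fix $m_0$, and write $A=A(m_0)$ and $B(a,b)=B(m_0;a,b)$. The last assumption says that expectations are self-reinforcing.

**(A3)** $\Phi(m_0)=0$, and $a\mapsto B(a,0)$ is strictly increasing on $[0,1]$.

In particular $A>0$. Set $\iota=1$ for (CL) and $\iota=0$ for (OL). The **jump condition** is the following problem for a number $c$ and a function $q\in C^1[0,1]$:
$$\nu A\,q'(a)+B\big(a,\iota\,q(a)\big)=c,\qquad q(0)=q(1)=0. \tag{1}$$
It has exactly one solution, by Lemma 5. For open-loop equilibria it gives the Rankine–Hugoniot speed $c=\int_0^1B(a,0)\,da$. For closed-loop equilibria with $H=|y|^2/2$ it gives
$$c=\frac{\int_0^1e^{\kappa a}B(a,0)\,da}{\int_0^1e^{\kappa a}\,da},\qquad \kappa=-\frac{\int h\,|n|^2\,dm_0}{\nu\int|n|^2\,dm_0}. \tag{2}$$
Thus $\nu\kappa$ is the average gain from turning the switch on, with each player weighted by her influence $|n|^2$.

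The phase selected by the $N$-player equilibrium is recorded by
$$p(t,\mathbf x)=\mathbb E_{t,\mathbf x}\,\chi(m_{\mathbf X_T}),\qquad\text{which solves }\mathcal Lp=0 .$$

**Theorem 1 (selection rule).** *Assume (A1)–(A3), and let $c$ be given by (1). For every $\eta>0$ there are $T_0,C>0$ and an open neighbourhood $\mathcal O$ of $m_0$ with the following property. Let $T\le T_0$, and let $\chi$ be any switch of any width $\delta$. Then for all large $N$ and all $\mathbf x$ with $m_{\mathbf x}\in\mathcal O$,*
$$\Phi(m_{\mathbf x})+cT\ge\delta+\eta T\ \Longrightarrow\ p(0,\mathbf x)\ge1-Ce^{-NT/C},$$
$$\Phi(m_{\mathbf x})+cT\le-\delta-\eta T\ \Longrightarrow\ p(0,\mathbf x)\le Ce^{-NT/C}.$$

The intuition is that $p$ passes from $0$ to $1$ in a layer of width $1/N$, where $D_ip$ is of order one. In closed loop the others react to player $i$, so her marginal cost contains the extra term $hD_ip$. Typical trajectories never visit the layer, but this term moves it.

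### The counterexample

The example is modelled on [DFT]. Take $d=1$, $L=a^2/2$ and $f=0$. Fix points $x_\pm$ and a smooth function $\varphi$ with compactly supported derivative such that
$$(\varphi,\varphi',\varphi'')(x_-)=(-1,0,0),\qquad(\varphi,\varphi',\varphi'')(x_+)=(1,1,0).$$
Let $m_0$ be uniform on $\{x_-,x_+\}$ and let $\Phi(m)=\int\varphi\,dm$. Let $\Gamma$ be smooth, even and convex, with $\Gamma(s)=|s|$ for $|s|\ge1$. With $\delta=T^2$ and $K\in\mathbb R$, set
$$\mathcal G(m)=-\delta\,\Gamma\big(\Phi(m)/\delta\big),\qquad g(x,m)=-\big(\varphi(x)-\Phi(m)+K\big)\,\Gamma'\big(\Phi(m)/\delta\big). \tag{3}$$
For $K=0$, $g$ is exactly the linear derivative of $\mathcal G$, with the usual normalization $\int g\,dm=0$. The potential of the game, for an initial law $\mu$, is
$$J(\alpha)=\tfrac12\,\mathbb E\int_0^T\alpha_t^2\,dt+\mathcal G(\operatorname{Law}X_T),\qquad dX=\alpha\,dt+\sqrt{2\nu}\,dW,\quad X_0\sim\mu .$$

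Let $u_\pm$ solve $\partial_tu+\nu u''=\frac12(u')^2$ with $u_\pm(T)=\mp\varphi$. Let $X^\pm$ be the state under the feedback $-u_\pm'$, and let $m_t^\pm$ be its law.

Start the players independently with law $\mu$. Let $X^{i,\pm}$ be the copy of $X^\pm$ driven by $(X_0^i,W^i)$. We say that the equilibria *converge to* $m^\pm$ if
$$\frac1N\sum_i\mathbb E\sup_{t\le T}|X^i_t-X_t^{i,\pm}|\to0 .$$
This implies convergence of the empirical measures to $m^\pm$.

**Theorem 2.** *Put $\lambda=(1+K)/\nu$ and $c(K)=\frac12(\coth\lambda-1/\lambda)$, with $c(-1)=0$. For each $\eta>0$ there are $T_0>0$ and an open neighbourhood $\mathcal O$ of $m_0$ such that the following holds. Let $T\le T_0$ and $\mu\in\mathcal O$, and suppose that $z=\Phi(\mu)/T$ satisfies $|z|<\frac12-\eta$.*

*(a) For each $N\geq2$, the game has a unique open-loop equilibrium. It also has a unique closed-loop equilibrium among all bounded, possibly path-dependent, feedbacks.*

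*(b) The flows $m^+$ and $m^-$ are distinct mean field equilibria.*

*(c) If $\pm z>\eta$, then $m^\pm$ is the unique minimizer of $J$. It is stable in the sense of [DJS, Definition 1.3], and the open-loop equilibria converge to it.*

*(d) If $\pm(z+c(K))>\eta$, then the closed-loop equilibria converge to $m^\pm$.*

For small $T$, every $z\in(-\frac12,\frac12)$ is attained in $\mathcal O$: change the two weights of $m_0$ by $O(T)$.

**Corollary 3.** *There is a game satisfying the hypotheses of [DJS, Theorem 1.8], and a nonempty open set of initial laws, for which the minimizer is unique and stable but the closed-loop equilibria converge to a different mean field equilibrium.*

*Proof.* Take $E=\mathbb R$, $\nu=1$, $K=0$ and $\varphi$ nondecreasing. The Lagrangian is quadratic, and $\mathcal G$ is bounded with bounded derivatives of all orders. The game is submodular because
$$D_{mm}\mathcal G(m,x,x')=-\delta^{-1}\Gamma''(\Phi/\delta)\,\varphi'(x)\varphi'(x')\le0.$$
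Here $c(0)=1/(e^2-1)>0.15$. Take $\eta=0.01$ and $-0.14<z<-0.01$. The minimizer and the open-loop limit are $m^-$. The closed-loop limit is $m^+$. ∎

**Corollary 4.** *For each $\eta>0$ there are constants $K_\pm$ with the following property. For small $T$, and all $\mu$ near $m_0$ with $|z|<\frac12-\eta$, the closed-loop equilibria for $K=K_\pm$ converge to $m^\pm$. The two games have the same mean field best-response map, the same potential and the same open-loop equilibria.*

*Proof.* We have $c(K)\to\pm\frac12$ as $K\to\pm\infty$. Apply Theorem 2 with $\eta/2$. The term of $g^i$ containing $K$ does not depend on $x_i$. ∎

If $E=\mathbb R$ and $\varphi$ is even, uniqueness makes $v^i$ even in every variable. It then solves the Nash system on $[0,\infty)^N$ with Neumann conditions. So the same failure of selection occurs for states reflected at a boundary, the type of dynamics studied in [BWY].

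## 3. The shock profile

**Lemma 5.** *Problem (1) has a unique solution. It satisfies $B(0,0)<c<B(1,0)$, $q>0$ on $(0,1)$, and $q'(0)>0>q'(1)$.*

*Proof.* By (A1), $B$ is globally Lipschitz in $b$. So for each $c$ the equation with $q(0)=0$ has a unique solution on $[0,1]$, and $q(1)$ is continuous and strictly increasing in $c$.

Write $B(a,\iota q(a))=B(a,0)+\nu A\,k(a)q(a)$ with $k$ bounded. Then
$$\nu A\,e^{\int_0^ak}\,q(a)=\int_0^ae^{\int_0^{a'}k}\big(c-B(a',0)\big)\,da' .$$
Hence $q(1)<0$ for $c=B(0,0)$ and $q(1)>0$ for $c=B(1,0)$. For the unique root $c$, the integrand changes sign once, from positive to negative. Thus $q>0$ on $(0,1)$. The signs of $q'(0)$ and $q'(1)$ follow from (1). ∎

For $H=|y|^2/2$ we have $k\equiv\iota\kappa$, which gives (2).

Let $P:\mathbb R\to(0,1)$ solve $P'=q(P)$ with $P(0)=\frac12$. Then $P$ increases from $0$ to $1$, the ratio $P''/P'=q'(P)$ is bounded, and $1-P(s)\le Ce^{-s/C}$.

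## 4. Estimates that hold through shocks

Throughout, $T$ is small and $N\ge1/T$. Constants do not depend on $N,T,\delta,\chi$.

Put $\varepsilon=N^{-3/4}$. We take $N$ so large, depending on $\chi$, that $f^i,g^i,D_if^i,D_ig^i$ are within $\varepsilon$ of $f,g,D_xf,D_xg$ evaluated at $(x_i,m_{\mathbf x})$. Nothing else about $f^i,g^i$ is used. In particular, Theorem 1 also holds when each player is included in her own empirical measure.

Define $e^i$ by
$$Y^i=D_xg_0+p\,D_xh+\iota\,h\,D_ip+e^i, \tag{4}$$
where $g_0$, $h$ and their derivatives are evaluated at $(x_i,m_{\mathbf x})$.

**Proposition 6.** *If $t\le t'\le\min(T,t+2/N)$, then for all $\mathbf x$,*
$$N\,\mathbb E_{t,\mathbf x}\int_t^{t'}\Big(\frac1N\sum_i|e^i|\Big)^2ds\le C\big(\sqrt T+N^{-1/3}\big), \tag{5}$$
$$\mathbb E_{t,\mathbf x}\exp\Big(\theta\int_t^{t'}\sum_i|\alpha^i|\,ds\Big)\le C_\theta\quad\text{for every }\theta>0. \tag{6}$$

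*Proof for (OL).* The maximum principle and (A1) give $|Y^i|\le C$ for small $T$. So $\alpha^i$ is bounded, which proves (6). Next,
$$Y^i(t,\mathbf x)=\mathbb E_{t,\mathbf x}\big[(D_xg_0+\chi D_xh)(X_T^i,m_{\mathbf X_T})\big]+O(T+\varepsilon).$$
Since $\mathbb E|X_T^j-x_j|\le C\sqrt T$ for all $j$, we get $|e^i|\le C(\sqrt T+\varepsilon)$. This proves (5). ∎

The rest of this section treats (CL). In [CDLL], $v^i$ is compared with a smooth solution of the master equation. None exists here. We use instead the value of an extra player who observes the game but does not affect it.

### Step 1. Notation

For $F\ge0$ put
$$[\![F]\!]=\sup_{t,\mathbf x}\mathbb E_{t,\mathbf x}\int_t^TF(s,\mathbf X_s)\,ds .$$
Let $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ on $\mathbb R^d$, and $\langle\xi\rangle=1$ on $\mathbb T^d$. For functions of $\xi\in E$ we use the Hilbert norm
$$\|F\|^2=|F(0)|^2+\sum_{l=1}^{d+2}\int\langle\xi\rangle^4|D^lF|^2d\xi .$$
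Sobolev's inequality gives $|DF(\xi)|\le C\langle\xi\rangle^{-2}\|F\|$. Hence $\sup(|F|+|DF|)\le C\|F\|$.

For a function $F(t,\xi,\mathbf x)$, the operators $\mathcal L$ and $D_j$ act on $(t,\mathbf x)$ only. Apply Itô's formula to $F$, to its $\xi$-derivatives and to their squares, and integrate in $\xi$. This gives
$$\begin{aligned}\sup\|F\|&\le\sup\|F(T)\|+[\![\,\|\mathcal LF\|\,]\!],\\ 2\nu\Big[\!\!\Big[\sum_j\|D_jF\|^2\Big]\!\!\Big]&\le\sup\|F(T)\|^2+2\sup\|F\|\;[\![\,\|\mathcal LF\|\,]\!].\end{aligned} \tag{7}$$
In particular, $[\![\sum_j|D_jp|^2]\!]\le C$.

### Step 2. The extra player

Let $V(t,\xi,\mathbf x)$ solve
$$\mathcal LV+\nu\Delta_\xi V=H(\xi,D_\xi V)-f(\xi,m_{\mathbf x}),\qquad V(T,\xi,\mathbf x)=g(\xi,m_{\mathbf x}). \tag{8}$$
This scalar semilinear equation has a smooth solution for as long as $D_\xi V$ stays bounded.

Let $\mathbf w$ be the vector of $\xi$-derivatives of $V$ of orders $1,\dots,d+4$, and let
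$$\mathcal M=\mathcal L+\nu\Delta_\xi-H_y(\xi,D_\xi V)\cdot D_\xi.$$
The coefficients of $\mathcal L$ do not depend on $\xi$. Differentiating (8) therefore gives $|\mathcal M\mathbf w|\le\Theta(|\mathbf w|)$, where $\Theta$ is an increasing function depending only on $H$ and $f$. The terminal value of $\mathbf w$ is bounded independently of $\chi$. By the maximum principle, $V$ exists on $[0,T]$ and $|V|+|\mathbf w|\le C$ for small $T$.

Let $\omega=\langle\xi\rangle^{-d-2}$. By (A2) and the bound just proved,
$$|\mathcal M\mathbf w|\le C(\omega+|\mathbf w|),\qquad|\mathbf w(T)|\le C\omega,\qquad|\mathcal M\omega|\le C\omega .$$
Gronwall's lemma along the diffusion generated by $\mathcal M$ gives $|\mathbf w|\le C\omega$. Hence $\|V\|+\|\mathcal LV\|\le C$. With $I_j=\|D_jV\|$, (7) yields
$$\Big[\!\!\Big[\sum_jI_j^2\Big]\!\!\Big]\le C. \tag{9}$$
This is a form of the principle that total influence is bounded in the presence of noise; compare [AS, La20].

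### Step 3. Comparison with the real players

Put $r^i(t,\mathbf x)=v^i(t,\mathbf x)-V(t,x_i,\mathbf x)$. Evaluating all derivatives of $V$ at $\xi=x_i$, put
$$\beta^i=Y^i-D_\xi V=D_iV+D_ir^i .$$
The chain rule, (CL) and (8) give
$$\mathcal Lr^i=H(x_i,Y^i)-H(x_i,D_\xi V)-H_y(x_i,Y^i)\cdot\beta^i-2\nu\operatorname{div}_\xi D_iV-\big(f^i-f(x_i,m_{\mathbf x})\big).$$
Since $H_{yy}$ is bounded,
$$|\mathcal Lr^i|\le C(|\beta^i|^2+I_i+\varepsilon)\le C_0\big(|D_ir^i|^2+I_i^2+I_i+\varepsilon\big),\qquad|r^i(T)|\le\varepsilon. \tag{10}$$
The maximum principle in (CL) bounds $v^i$, so $|r^i|\le C$.

Let $\psi(r)=\cosh(2C_0r/\nu)-1$, so that $C_0|\psi'|\le\nu\psi''/2$. On the range of $r^i$, $\psi(r)$ is comparable to $r^2$ and $|\psi'(r)|\le C|r|$. From the identity
$$\mathcal L\psi(r^i)=\psi'(r^i)\,\mathcal Lr^i+\nu\psi''(r^i)\sum_j|D_jr^i|^2 \tag{11}$$
we get
$$\mathcal L\psi(r^i)\ge C^{-1}|D_ir^i|^2-C\big(I_i^2+|r^i|^2+\varepsilon^2\big).$$
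Sum over $i$, apply Itô's formula, and use (9) and $N\varepsilon^2\le1$:
$$\sum_i|r^i(t,\mathbf x)|^2+\mathbb E_{t,\mathbf x}\int_t^T\sum_i|D_ir^i|^2ds\le C+C\int_t^T\sup_{\mathbf x'}\sum_i|r^i(s,\mathbf x')|^2ds .$$
Gronwall's lemma and (9) give
$$\sum_i|r^i|^2\le C,\qquad\Big[\!\!\Big[\sum_i\big(|D_ir^i|^2+|\beta^i|^2\big)\Big]\!\!\Big]\le C. \tag{12}$$

We can now prove (6). We have $|\alpha^i|\le C(1+|\beta^i|)$. Put $Q=\int_t^T\sum_i|\beta^i|^2ds$. Since $N(t'-t)\le2$, Cauchy–Schwarz gives
$$\int_t^{t'}\sum_i|\alpha^i|\,ds\le C(1+\sqrt Q).$$
Khasminskii's lemma states that $[\![F]\!]\le\frac12$ implies $\mathbb E_{t,\mathbf x}\exp\int_t^TF\,ds\le2$. By (12), $\mathbb Ee^{Q/C}\le2$, and (6) follows.

### Step 4. From bounded to small

The bound (12) is not enough for (5). We improve it by truncation, in the manner of [BG].

Let $\ell=N^{-1/3}$, and use (11) with $\psi(r)=\ell(\sqrt{\ell^2+r^2}-\ell)$. This function is convex and satisfies
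$$0\le\psi\le r^2/2,\qquad|\psi'|\le\min(\ell,|r|),\qquad\psi''\ge\tfrac13\ \text{ on }[-\ell,\ell].$$
By (9), (10), (12) and Cauchy–Schwarz,
$$\begin{aligned}\Big[\!\!\Big[\sum_i|D_ir^i|^2\mathbf 1_{\{|r^i|\le\ell\}}\Big]\!\!\Big]&\le CN\varepsilon^2+C\ell\Big[\!\!\Big[\sum_i|\beta^i|^2\Big]\!\!\Big]+C\Big[\!\!\Big[\sum_i|r^i|(I_i+\varepsilon)\Big]\!\!\Big]\\&\le C(\ell+\sqrt T).\end{aligned}$$
By (12), at each point at most $C/\ell^2$ indices satisfy $|r^i|>\ell$. Hence
$$\frac1N\Big(\sum_i|D_ir^i|\Big)^2\le2\sum_i|D_ir^i|^2\mathbf 1_{\{|r^i|\le\ell\}}+\frac C{N\ell^2}\sum_i|D_ir^i|^2 .$$
Combining the last two estimates with (12),
$$\Big[\!\!\Big[\frac1N\Big(\sum_i|D_ir^i|\Big)^2\Big]\!\!\Big]\le C\big(\sqrt T+N^{-1/3}\big). \tag{13}$$

### Step 5. The two-phase structure

Let
$$\widetilde V=V-g_0(\xi,m_{\mathbf x})-p(t,\mathbf x)\,h(\xi,m_{\mathbf x}),$$
so that $\widetilde V(T)=0$. By (A2), applying $D_j$ or $\Delta_j$ to $g_0(\cdot,m_{\mathbf x})$ or $h(\cdot,m_{\mathbf x})$ gives a function of norm $O(1/N)$. Since $\mathcal Lp=0$,
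$$\|\mathcal L\widetilde V\|\le C+\frac CN\sum_j\big(|\beta^j|+|D_jp|\big).$$
Thus $[\![\,\|\mathcal L\widetilde V\|\,]\!]\le C(T+\sqrt{T/N})\le CT$. By (7),
$$\|\widetilde V\|\le CT,\qquad\Big[\!\!\Big[\sum_j\|D_j\widetilde V\|^2\Big]\!\!\Big]\le CT^2. \tag{14}$$

Finally, $Y^i=D_\xi V+D_iV+D_ir^i$. Comparing with (4),
$$e^i=D_\xi\widetilde V+D_i\widetilde V+D_ir^i+O(1/N).$$
Therefore
$$N\Big(\frac1N\sum_i|e^i|\Big)^2\le CNT^2+C\sum_i\|D_i\widetilde V\|^2+\frac CN\Big(\sum_i|D_ir^i|\Big)^2.$$
Integrate over $[t,t']$ and use (13) and (14). This proves (5) and completes the proof of Proposition 6. ∎

## 5. Proof of Theorem 1

The substitution $(\Phi,\chi,g_0,h)\mapsto(-\Phi,1-\chi,g_0+h,-h)$ preserves the game and the assumptions. It sends $(p,c,q(a))$ to $(1-p,-c,q(1-a))$. So it suffices to prove the first implication.

We compare $p$ with a travelling wave, as in classical front propagation [FM]. The errors $e^i$ are small only on average, so the comparison is made on successive time intervals of length about $1/N$.

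**The barrier.** Choose a convergence-determining sequence of smooth functions $\psi_l$ with $\|\psi_l\|_{C^2}\le1$. Put
$$\rho(m)=\sum_{l\ge1}2^{-l}\Big(\int\psi_l\,d(m-m_0)\Big)^2 .$$
Then $\rho$ is continuous, and $\rho(m)\to0$ if and only if $m\to m_0$. Also $D_j\rho(m_{\mathbf x})$ and $\Delta_j\rho(m_{\mathbf x})$ are $O(1/N)$.

The function
$$F(m,a)=B(m;a,\iota q(a))+\nu A(m)q'(a)-c$$
is bounded. By (1), it tends to $0$ uniformly in $a\in[0,1]$ as $m\to m_0$. Fix $\Lambda\ge1$ such that $F\ge-\eta/8-\Lambda\rho$ everywhere.

Let $\zeta\in(0,1)$ be small, and choose $s_0$ with $(1+\zeta)P(-s_0)\le\zeta$. Define
$$S=N\Big[\Phi(m_{\mathbf x})-\delta+(T-t)\big(c-\tfrac\eta2-\Lambda\rho(m_{\mathbf x})\big)\Big]-s_0,\qquad u=(1+\zeta)P(S)-\zeta .$$
We have $u\le1$ everywhere, and $u(T)\le0$ where $\Phi\le\delta$. Thus $w=p-u$ satisfies $w(T)\ge0$.

Assume $\Lambda T\le1$. Evaluating $n,g_0,h$ at $(x_j,m_{\mathbf x})$ and $P$ at $S$, put
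$$n_j=D_jS=n+O(\Lambda T),$$
$$\pi^j=D_xg_0+uD_xh+\iota hD_ju=D_xg_0+PD_xh+\iota q(P)\,h\,n+O(\zeta+\Lambda T).$$
Define $R$ by
$$NR=\partial_tS+\nu\sum_j\Delta_jS-\sum_jH_y(x_j,\pi^j)\cdot n_j+\nu q'(P)\sum_j|n_j|^2 .$$
Since $\sum_j\Delta_j\Phi(m_{\mathbf x})=\int\operatorname{div}_xn\,dm_{\mathbf x}+O(1/N)$, we obtain
$$R=\tfrac\eta2+\Lambda\rho(m_{\mathbf x})+F(m_{\mathbf x},P)+O(\zeta+\Lambda T+1/N).$$
The implied constants do not depend on $\Lambda$ or $\zeta$. Fix $\zeta$ and $T_0$ so small that $R\ge\eta/4$. From now on, constants may depend on $\eta$, $\Lambda$ and $\zeta$.

**The equation for $w$.** By (4),
$$\alpha^j+H_y(x_j,\pi^j)=-M_j\big(wD_xh+\iota hD_jw+e^j\big),$$
where $M_j$ is an average of $H_{yy}$ along a segment. It is symmetric and bounded. The chain rule gives
$$\mathcal Lu=(1+\zeta)P'(S)\Big[NR+\sum_j\big(\alpha^j+H_y(x_j,\pi^j)\big)\cdot n_j\Big].$$
Since $\mathcal Lp=0$, it follows that
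$$\mathcal Lw-\sum_jb_j\cdot D_jw-kw=-(1+\zeta)NP'(S)\,(R-\bar e), \tag{15}$$
where
$$b_j=\iota(1+\zeta)P'hM_jn_j,\qquad k=(1+\zeta)P'\sum_jn_j\cdot M_jD_xh,\qquad\bar e=\frac1N\sum_jn_j\cdot M_je^j .$$
We have $|b_j|\le C$, $|k|\le CN$ and $|\bar e|\le\frac CN\sum_j|e^j|$.

**One time step.** Suppose that $1/N\le t'-t\le2/N$ and $w(t',\cdot)\ge0$. Start the equilibrium process at $(t,\mathbf x)$ and write $S_s=S(s,\mathbf X_s)$. Put
$$\mathcal E_s=\exp\Big(-\int_t^sk-\frac1{\sqrt{2\nu}}\sum_j\int_t^sb_j\cdot dW^j-\frac1{4\nu}\int_t^s\sum_j|b_j|^2\Big),\qquad G_s=\mathcal E_s\,\frac{P'(S_s)}{P'(S_t)} .$$
Itô's formula for $\mathcal E_s\,w(s,\mathbf X_s)$, together with (15), gives
$$w(t,\mathbf x)\ge(1+\zeta)P'(S_t)\;N\,\mathbb E\int_t^{t'}G_s\,(R-\bar e)\,ds. \tag{16}$$

The function $\log P'$ is Lipschitz. Moreover, $|\mathcal LS|\le CN+C\sum_j|\alpha^j|$ and $\sum_j|n_j|^2\le CN$. Hence, for $s\in[t,t']$,
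$$|\log G_s|\le C\Big(1+\int_t^{t'}\sum_j|\alpha^j|+|Z_s|+|Z'_s|\Big),$$
where $Z,Z'$ are continuous martingales starting at $0$ with quadratic variation at most $C$. By (6) and Hölder's inequality, there is a constant $C_1$ with $\mathbb EG_s^2+\mathbb EG_s^{-1}\le C_1$. By Jensen's inequality, $\mathbb EG_s\ge1/C_1$.

Now use $R\ge\eta/4$, Cauchy–Schwarz and (5):
$$N\,\mathbb E\int_t^{t'}G_s(R-\bar e)\,ds\ge\frac\eta{4C_1}-C\sqrt{C_1}\,\big(\sqrt T+N^{-1/3}\big)^{1/2}.$$
Since $N\ge1/T$, the right side is positive once $T_0$ is small enough. Then (16) gives $w(t,\cdot)\ge0$.

**Conclusion.** Divide $[0,T]$ into $\lfloor NT\rfloor$ equal intervals, each of length between $1/N$ and $2/N$. Backward induction gives $p(0,\cdot)\ge u(0,\cdot)$.

Let $\mathcal O=\{\Lambda\rho<\eta/4\}$. If $m_{\mathbf x}\in\mathcal O$ and $\Phi(m_{\mathbf x})+cT\ge\delta+\eta T$, then $S(0,\mathbf x)\ge N\eta T/4-s_0$. Therefore
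$$1-p(0,\mathbf x)\le2\big(1-P(S(0,\mathbf x))\big)\le Ce^{-NT/C}.\qquad∎$$

## 6. Proof of Theorem 2

The cost (3) has the required form, with
$$g_0=\varphi-\Phi+K,\qquad h=-2g_0,\qquad\chi=\tfrac12\big(1+\Gamma'(\Phi/\delta)\big),\qquad n=\varphi' .$$
At $m_0$ we find $A=\frac12$, $B(a,0)=a-\frac12$ and $\kappa=2\lambda$. So (A1)–(A3) hold. The open-loop speed is $0$. By (2), the closed-loop speed is $c(K)$.

### Part (b)

By the Hopf–Cole formula, the derivatives of $u_\pm$ are bounded uniformly for $T\le1$. Put $\mathcal V_\pm=\int u_\pm(0,\cdot)\,d\mu$. Taylor's and Itô's formulas give
$$\mathcal V_+-\mathcal V_-=-2T\Big(z+\nu\int\varphi''d\mu\Big)+O(T^2), \tag{17}$$
$$\Phi(m_T^\pm)=T\Big(z+\nu\int\varphi''d\mu\pm\int(\varphi')^2d\mu\Big)+O(T^2).$$
Choose $\mathcal O$ so that $|\nu\int\varphi''d\mu|+|\int(\varphi')^2d\mu-\frac12|<\eta/4$ on it. Then for small $T$,
$$\pm\Phi(m_T^\pm)\ge\eta T/2>\delta .$$
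So $g(\cdot,m_T^\pm)$ equals $\mp\varphi$ up to a constant, and the best response to $m^\pm$ is $-u'_\pm$. This proves (b).

### The minimizer

Suppose $z<-\eta$; the other case is symmetric. By Itô's formula, every control satisfies
$$J_\pm(\alpha):=\tfrac12\mathbb E\int_0^T\alpha^2dt\mp\mathbb E\varphi(X_T)=\mathcal V_\pm+\tfrac12\mathbb E\int_0^T|\alpha_t+u'_\pm(t,X_t)|^2dt .$$
Since $\Gamma(s)\le|s|+1$, we have $J\ge\min(J_+,J_-)-\delta$. The feedback $-u_-'$ has $J=\mathcal V_-$. By (17), $\mathcal V_+>\mathcal V_-+\delta$.

Now let $J(\alpha)\le\mathcal V_-$. The preceding facts force $J_-(\alpha)\le\mathcal V_-+\delta$. Gronwall's lemma then gives
$$\mathbb E|X_T-X_T^-|\le C\sqrt{T\delta}=CT^{3/2}.$$
So $\mathbb E\varphi(X_T)\le-\eta T/2+CT^{3/2}<-\delta$. Thus $J(\alpha)=J_-(\alpha)$, which forces $\alpha_t=-u'_-(t,X_t)$. The minimizer is therefore unique.

Stability means that the linearized mean field game system has only the zero solution. Near $m_T^-$, $D_xg$ does not depend on $m$, so the linearized value function is constant in $x$. The linearized Fokker–Planck equation then has zero data and no source, so its solution vanishes. The linearized value function then vanishes too.

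### Convergence in (c) and (d)

We treat the sign $+$. Apply Theorem 1 with $\eta/2$, noting that $\delta\le\eta T/2$ for small $T$. By the law of large numbers for the initial states, $\mathbb Ep(0,\mathbf X_0)\to1$.

For (CL), let $w=D_\xi V-u_+'(t,\xi)$. Then $\mathcal Mw=u_+''\,w$ and $|w(T)|\le C(1-\chi)$. The Feynman–Kac formula gives $|w|\le C(1-p)$. Hence
$$|\alpha^i+u'_+(t,x_i)|\le C(1-p)+|\beta^i| .$$

For (OL), let $w^i=Y^i-u'_+(t,x_i)$. Then $\mathcal Lw^i=u_+''\,w^i$, and the same argument gives
$$|\alpha^i+u_+'(t,x_i)|\le C(1-p+\varepsilon).$$

In both cases $p(t,\mathbf X_t)$ is a martingale. Using (12) in the closed-loop case, we obtain
$$\frac1N\sum_i\mathbb E\int_0^T|\alpha_t^i+u_+'(t,X_t^i)|\,dt\le C\big(1-\mathbb Ep(0,\mathbf X_0)\big)+CN^{-1/2}\longrightarrow0 .$$
Since $u_+'$ is Lipschitz, Gronwall's lemma gives convergence to $m^+$.

### Part (a)

Here $N$ is fixed, and constants may depend on all the data.

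**Open loop.** If $T\sup|\varphi''|<1$, each player's cost is strictly convex in her own control. So the Pontryagin conditions are necessary and sufficient. They form a nondegenerate Lipschitz forward-backward SDE. This has a unique solution, given by the solution of (OL); see [De] and [DJS, §1.2].

**Closed loop: existence.** Existence for quadratic systems of this type goes back to [BF]; see also [XZ]. We include a short argument. The local solution of (CL) is unique and persists while $Dv$ is bounded, so we need an a priori gradient bound.

Each $v^i$ solves $\partial_tv^i+\nu\Delta v^i+\mathbf b^i\cdot Dv^i=0$, where $\mathbf b^i$ is $(\alpha^1,\dots,\alpha^N)$ with its $i$-th entry halved. So $|v^i|\le\sup|g^i|$. Since $\mathcal Lv^i=-|\alpha^i|^2/2$, we also have $[\![\sum_i|\alpha^i|^2]\!]\le C$.

BMO bounds are preserved, up to constants, by a Girsanov transformation generated by a BMO martingale [Ka]. So the same bound holds along the driftless process. The law of that process therefore has bounded entropy relative to the law of the diffusion with drift $\mathbf b^i$. Consequently, an event of probability at least $c_1>0$ for the driftless process has probability at least some $c_2>0$ for this diffusion.

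Consider a cylinder $Q_r=[t,t+r^2]\times B_r(\mathbf x)$. On at least half of its top face, $v^i$ lies on one side of the midpoint of its range over $Q_r$. From any point of $Q_{r/2}$, the driftless process exits $Q_r$ through that set with probability at least some $c_1>0$, independent of $r$. Optional stopping gives
$$\operatorname{osc}_{Q_{r/2}}v^i\le(1-c_2/2)\operatorname{osc}_{Q_r}v^i .$$
Together with smoothness near $T$, this bounds $v(t)$ in $C^\sigma$ for some $\sigma\in(0,1)$, uniformly on the interval of existence.

Let $M$ be the supremum of $|Dv|$ on $[t,T]$. Heat kernel estimates bound $v$ in $C^{2-\sigma/2}$ by $C(1+M^2)$. Interpolation gives
$$M\le C(1+M^2)^{\vartheta},\qquad\vartheta=\frac{1-\sigma}{2-3\sigma/2}<\frac12 .$$
So $M\le C$ and the solution is global. The usual verification argument shows that $(\alpha^i)$ is a Nash equilibrium.

**Closed loop: uniqueness.** Let $\mathbf a=(a^i)$ be any equilibrium in bounded path-dependent feedbacks. By martingale representation, player $i$'s expected remaining cost $U^i$ satisfies
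$$dU^i=-\tfrac12|a^i|^2dt+Z^i\cdot(d\mathbf X-\mathbf a\,dt).$$
A deviation to $b$ changes her cost by
$$\tfrac12\,\mathbb E^b\int_0^T\big(|b+Z^{ii}|^2-|a^i+Z^{ii}|^2\big)dt .$$
For each $R>0$, take $b=-Z^{ii}$ where $|Z^{ii}|\le R$, and $b=a^i$ elsewhere. This shows that $a^i=-Z^{ii}$ almost everywhere.

The differences $U^i-v^i(t,\mathbf X_t)$ vanish at time $T$. Their drifts are bounded by
$$C\sum_j|a^j-\alpha^j|\le C\sum_j|Z^j-Dv^j| .$$
The standard $L^2$ estimate for backward SDEs shows that these differences vanish and that $Z^j=Dv^j$. Hence $a^i=\alpha^i$ almost everywhere. ∎
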